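\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gcl}{gcl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
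\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}

\title{Finite width in higher rank quaternionic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an irreducible uniform lattice in a product of at least two groups $\SL_2(F_i)$, where the $F_i$ are local fields of characteristic zero. We prove that every conjugacy class and every word has finite width in $\Gamma$. It follows that $\Gamma$ has finite commutator width, that every conjugation-invariant norm on $\Gamma$ is bounded, and that the word width conjecture of Avni and Meiri holds for all groups of type $A_1$. The proof is unconditional and does not use the Congruence Subgroup Property.
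\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about width in uniform arithmetic lattices. A subset $C$ of a group has \emph{finite width} if there is an $n$ such that every element of $\langle C\rangle$ is a product of at most $n$ elements of $C\cup C^{-1}$. A word has finite width if its set of values does. Avni and Meiri were led to this notion by their work on the model theory of arithmetic groups. They conjectured that finite word width separates higher rank from rank one \cite[Conjecture 1.8]{AM}. The rank one half is a theorem of Bestvina--Bromberg--Fujiwara \cite{BBF}. For the commutator word, the higher rank half is a question of Burger and Monod \cite{BM}.

For Chevalley groups, finite width follows from bounded generation by unipotent elements, see \cite{CK,Tav,Mor}. Uniform lattices have no unipotent elements and are not boundedly generated \cite{CRRZ}. The closest earlier result for them that we know of is \cite{AM2}: under the Generalized Riemann Hypothesis, conjugacy classes have finite width in many $S$-arithmetic spin groups of dimension at least $17$. Like Kneser's work \cite{Kne}, this concerns groups with a large supply of semisimple subgroups. We treat groups at the other extreme, whose only proper connected rational subgroups are tori.

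We work in the following setting.

\begin{setting}\label{set:main}
$K$ is a number field, $S$ is a finite set of places that includes the archimedean ones, and $A$ is the ring of $S$-integers. $D$ is a quaternion division algebra over $K$ that splits at two or more places of $S$, and $G=\SL_1(D)$. Finally, $\cO$ is a maximal $A$-order in $D$ and $\Gamma=G(K)\cap\cO$.
\end{setting}

For example, $\Gamma$ can be the group of Hurwitz quaternions of norm one over $\Z[1/pq]$, for distinct odd primes $p,q$. By Margulis's Arithmeticity Theorem \cite{Mar}, every lattice as in the abstract is abstractly commensurable with some $\Gamma$. This includes the irreducible uniform lattices in $\SL_2(\mathbb R)^2$ and in $\SL_2(\mathbb C)^2$.

Our main result is:

\begin{theorem}\label{thm:main}
Under Setting \ref{set:main}, let $\Lambda$ be a group that is abstractly commensurable with $\Gamma$. Every conjugation-invariant subset of $\Lambda$ has finite width.
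\end{theorem}

We list some consequences, for $\Lambda$ as in the theorem.

\begin{corollary}\label{cor:words}
Every word has finite width in $\Lambda$. In particular, $\Lambda$ has finite commutator width.
\end{corollary}

The corresponding statement for $D=M_2(K)$ is due to Carter, Keller and Paige, see \cite{Mor}. Hence the conjecture of Avni and Meiri holds for every group of type $A_1$ over a number field.

\begin{corollary}\label{cor:norms}
Every conjugation-invariant norm on $\Lambda$ is bounded.
\end{corollary}

To see this, apply the theorem to the conjugates of a finite generating set. Thus $\Lambda$ is bounded in the sense of \cite{BIP}, which answers a question of Gal and K\k{e}dra \cite{GK} for these lattices.

\begin{corollary}\label{cor:def}
Every finite index subgroup of $\Lambda$ is definable, with parameters, in the language of groups.
\end{corollary}

Indeed, a normal subgroup of finite index is a finite product of sets of the form $C\cup C^{-1}\cup\{1\}$, where $C$ is a conjugacy class. By contrast, the proper definable subgroups of a torsion-free hyperbolic group are cyclic \cite{KM}.

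We now describe the proof. As in \cite{Mor,AM2}, we pass to an ultrapower $\Gamma^*$. The task is then to show that the normal closure $N$ of an element $\alpha\in\Gamma$ has finite index in $\Gamma^*$. The main point is to compare $N$ with its conjugates by non-integral elements of $G(K)$.

Higher rank provides the comparison in the following way. For many $y$, the centralizer of $z=[\alpha,y]$ contains a unit that is independent of $z$. If $z$ is trivial modulo a prime $\pi$ and this second unit is not, then $z$ lies in a conjugate of $N$ in which it had no reason to lie. We cannot write the second unit down, but genus theory controls its square class. A sieve argument then shows that the unit is non-trivial modulo $\pi$ for a set of $y$ of positive density. An ergodic argument turns positive density into finite index.

The remaining steps follow the usual division of the Congruence Subgroup Problem into a centrality statement and a computation of a metaplectic kernel. We show that $\Gamma^*/N$ is nilpotent up to finite groups, and then we bound an abelianization.

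\begin{remark}
The method does not reach $\SL_1(D)$ for division algebras of higher degree, where genus theory is not available. Also, our bound depends on the conjugacy class. We therefore do not obtain the uniform bound conjectured in \cite{AM2}, which would imply the Congruence Subgroup Property. See \cite{Rap} for that problem.
\end{remark}

Here is the plan of the paper. In \S\ref{sec:prelim}, we fix notation and collect facts about approximation, class fields and ultrapowers. The ergodic argument is in \S\ref{sec:density} and the sieve argument is in \S\ref{sec:units}. We combine them in \S\ref{sec:steps}. In \S\ref{sec:rational}, we study conjugacy classes in $G(K)$. Nilpotence is proved in \S\ref{sec:nilp}, and the abelianization is bounded in \S\ref{sec:ab}. We deduce Theorem \ref{thm:main} in \S\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and approximation}

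We write $\tr$, $\nr$ and $x\mapsto\bar x$ for the reduced trace, the reduced norm and the standard involution of $D$. Put $\disc(x)=\tr(x)^2-4$ and $[x,y]=xyx^{-1}y^{-1}$. Following \cite{AM}, $\gcl_\Gamma(x)$ consists of $1$ and the conjugates of $x^{\pm1}$.

Ideals and primes are non-zero ideals and primes of $A$. We put $|\fq|=|A/\fq|$ and $k_\fp=A/\fp$. The principal congruence subgroup of level $\fq$ is $\Gamma[\fq]$. A place written as a subscript denotes completion or closure. Removing from $S$ the finite places where $D$ ramifies preserves the commensurability class of $\Gamma$, so we assume that there are none. Fix two places $v,v'\in S$ where $D$ splits.

\begin{definition}
A set $E\subseteq G(K)$ is \emph{$\fq$-dense} if, for each $w\in\{v,v'\}$, its closure in the adelic points away from $w$ contains
\[
\prod_{u\in S\smallsetminus\{w\}}G(K_u)\times\prod_\fp\Gamma[\fq]_\fp .
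\]
It is \emph{dense} if it is $\fq$-dense for some $\fq$.
\end{definition}

Strong approximation says that $\Gamma[\fq]$ is $\fq$-dense. The next lemma is a case of \cite[Proposition 3.8]{AM}.

\begin{lemma}\label{lem:AM}
Let $e\in\Gamma[\fq]$ be non-central. Then $\gcl_{\Gamma[\fq]}(e)^n$ is dense, for some $n$ that depends only on $K$, $S$, $D$ and on a lower bound for the distances from $e$ to $\pm1$ at the real places where $D$ ramifies.
\end{lemma}

The following data are fixed until \S\ref{sec:end}.

\begin{setting}\label{set:alpha}
\begin{enumerate}
\item[]
\item $\alpha\in\Gamma$ is non-central, $\tr(\alpha)\ne0$, and $v$ splits in $L_0=K(\alpha)$. We put $d_0=\disc(\alpha)$ and write $D=L_0\oplus L_0j$, where $j\in\cO$, $j\alpha=\bar\alpha j$ and $j^2=\theta\in A$.
\item $\fa$ is an ideal such that some power of $\gcl_\Gamma(\alpha)$ is $\fa$-dense. It is divisible by $2\theta d_0\tr(\alpha)$ and by all primes of norm at most $100$. We put $\Delta=\Gamma[\fa]$.
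\item $\fb\subseteq4\fa$ is an ideal whose prime divisors generate the class group of $A$, and such that every unit congruent to $1$ modulo $\fb$ is the square of a unit congruent to $1$ modulo $\fa$. A prime is \emph{bad} if it divides $\fb$, and \emph{good} otherwise.
\item $\cU=\prod_\fp\cU_\fp$, where $\cU_\fp$ consists of the $x\in\cO_\fp^\times$ with $x\equiv1$ modulo $\fa$ and $\nr(x)\equiv1$ modulo $\fb$.
\end{enumerate}
\end{setting}

The ideal $\fb$ exists by Chevalley's theorem \cite{Che}. By its choice,
\begin{equation}\label{eq:U}
D^\times\cap\cU\subseteq A^\times\Delta .
\end{equation}
For $y=y_++y_-j$ in $G$, with $y_\pm\in L_0$, put $n(y)=\theta\nr(y_-)=\nr(y_+)-1$. Since $\alpha y\alpha^{-1}=y_++\alpha^2y_-j$, we have
\begin{equation}\label{eq:trace}
\tr[\alpha,y]=2-d_0\,n(y).
\end{equation}
Note that $-d_0=\nr(\alpha-\bar\alpha)$ is a norm from $L_0$. Whenever a good prime $\pi$ splits in $L_0$, we identify $\cO_\pi$ with $M_2(A_\pi)$ so that $\alpha$ is diagonal, and we let $\varpi$ be a uniformizer.

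\subsection{Class fields}

For a quadratic subfield $L\subseteq D$, let $\I_L$ be the group of ideles of $L$ away from $S$. The \emph{class} of an idele is its image in $\I_L/L^\times(\I_L\cap\cU)$. Let $H_L/L$ be the abelian extension with this Galois group. It is Galois over $K$. If $L=K(x)$ with $x\in\Gamma$, then $H_L/K$ is unramified at the good primes that do not divide $\disc(x)$. We identify a prime $\fP$ of $L$ over such a prime with an idele that is a uniformizer at $\fP$ and is $1$ elsewhere.

\begin{lemma}\label{lem:cheb}
Let $F/K$ be a finite Galois extension, let $x_1,\dots,x_n\in\Gamma$ be non-central, and put $L_i=K(x_i)$. For each $i$, let $P_i$ be a set of good primes and let $\tau_i\in\I_{L_i}$. Assume that:
\begin{enumerate}
\item The primes in $P_i$ are unramified in $F$ and do not divide $\disc(x_l)$ for $l\ne i$. At least one of them ramifies in $L_i$.
\item $\tau_i$ acts trivially on every subfield of $H_{L_i}$ that is abelian over $K$ and unramified at $P_i$.
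\end{enumerate}
Then infinitely many primes split completely in $FL_1\cdots L_n$ and have, for each $i$, a divisor $\fP_i$ in $L_i$ with the same class as $\tau_i$.
\end{lemma}

\begin{proof}
Let $J_i\subseteq\Gal(H_{L_i}/K)$ be generated by the inertia groups over $P_i$. It surjects onto $\Gal(L_i/K)$, so its fixed field is abelian over $K$. Hence the Artin symbol of $\tau_i$ lies in $J_i$. It therefore lifts to a product $\sigma_i$ of elements of inertia groups over $P_i$ in $\Gal(FH_{L_1}\cdots H_{L_n}/K)$. The element $\sigma_i$ is trivial on $F$ and on $H_{L_l}$ for $l\neq i$. Apply Chebotarev's theorem to $\sigma_1\cdots\sigma_n$.
\end{proof}

The next lemma is a version of a device from \cite{BMS}.

\begin{lemma}\label{lem:gcd}
For every finite Galois extension $F/K$ there is an integer $e$ with the following property. For every $L$ and every prime $\pi$ that is unramified in $FH_L$, infinitely many primes $\pi'$ have the same Frobenius class as $\pi$ in $FH_L$ and satisfy $\gcd(|\pi|-1,|\pi'|-1)\mid e$.
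\end{lemma}

\begin{proof}
Let $h$ be the order of the ray class group of $A$ modulo $\fb$. For $c\in\Gal(H_L/L)$ we have $(c\bar c)^h=1$, so $c^{2h}=(c/\bar c)^h$ lies in the commutator subgroup of $\Gal(H_L/K)$. It follows that, for $f=4h[F:\mathbb Q]$, every $f$th power in $\widehat\Z^\times$ is the cyclotomic character of an automorphism that fixes $FH_L$. Choose $u\in\widehat\Z^\times$ and $e\ge1$ with $(u^f-1)\widehat\Z=e\widehat\Z$. The Frobenius of $\pi$ fixes the $(|\pi|-1)$th roots of unity. By Chebotarev's theorem we can therefore take $|\pi'|\equiv u^f$ modulo $|\pi|-1$.
\end{proof}

\subsection{Ultrapowers}

A star denotes the ultrapower along a fixed non-principal ultrafilter $\omega$ on $\mathbb N$. An object is \emph{internal} if it is an ultraproduct of ordinary objects, and \emph{standard} if these can be taken to be equal.

In this subsection and in \S\S\ref{sec:steps}--\ref{sec:ab}, all primes, ideals, places, completions, ideles and extensions of $K^*$ are internal. We apply theorems about them coordinatewise. Subgroups and homomorphisms need not be internal. The word \emph{finite} keeps its usual meaning, and an ultraproduct of finite sets is called \emph{hyperfinite}. A subgroup of $G(K^*)$ is \emph{($\fq$-)dense} if it contains an internal ($\fq$-)dense set.

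Let $N=\bigcup_{n\in\mathbb N}\gcl_{\Gamma^*}(\alpha)^n$ be the normal closure of $\alpha$ in $\Gamma^*$. Let $\rho:\Gamma^*\to\Gamma^*/N$ be the quotient map, and put $Q=\rho(\Delta^*)$. Our goal is to show that $Q$ is finite. Since $N$ is $\fa$-dense,
\begin{equation}\label{eq:onto}
\rho(\Gamma^*[\fq])=Q\qquad\text{for every }\fq\subseteq\fa .
\end{equation}
For $g\in D^{*\times}$, put $N^g=g^{-1}Ng$.

\begin{lemma}\label{lem:intersect}
For all $g_1,g_2\in D^{*\times}$, the group $N^{g_1}\cap N^{g_2}$ is dense.
\end{lemma}

\begin{proof}
Both groups are dense, and both are normalized by some $\Gamma^*[\fq]$. Choose $e_i\in N^{g_i}\cap\Gamma^*[\fq]$ such that $e=[e_1,e_2]$ is non-central and has trace in $[-1,1]$ at the real places where $D$ ramifies. Then $e$ lies in the intersection, and the exponent in Lemma \ref{lem:AM} is standard.
\end{proof}

\section{Translates of sets of positive density}\label{sec:density}

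\subsection{Statement of the result}

Identify $D_v$ with $M_2(K_v)$ so that $\alpha$ is diagonal. Write $G_S=\prod_{w\in S}G(K_w)=\SL_2(K_v)\times G^v$, and let $|\cdot|$ be the normalized absolute value of $K_v$. If the upper left entry of $y\in G_S$ at $v$ is non-zero, then
\[
y=u^-(s)\,h(a)\,u^+(s')\,y^v,
\]
where $u^-$ and $u^+$ are the lower and upper elementary matrices, $h(a)=\diag(a,a^{-1})$ and $y^v\in G^v$. Fix $\lambda\in K_v$ with $|\lambda|>1$ and a compact ball $\Omega\subseteq K_v^\times$. For $X=|\lambda|^{2R}$, with $R\in\mathbb N$, and for $U\subseteq G^v$, put
\[
B(X,U)=\{y\mid s,s'\in\Omega,\ X\le|a|^2<|\lambda|^2X,\ y^v\in U\}.
\]

Let $U$ be a product of balls. These sets have volume $\asymp X$ and are H\"older well-rounded. By the Jacquet--Langlands correspondence and \cite{GJ}, the actions of $\SL_2(K_v)$ on the spaces $\Gamma[\fq]\backslash G_S$ have a uniform spectral gap. The counting theorem of Gorodnik and Nevo \cite[\S1.2]{GN} therefore gives $\kappa>0$ such that, uniformly in $\fq$ and in $y_0\in\Gamma$,
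\begin{equation}\label{eq:count}
|\Gamma[\fq]y_0\cap B(X,U)|=\frac{\vol B(X,U)}{[\Gamma:\Gamma[\fq]]}+O(X^{1-\kappa}).
\end{equation}
Here $\Gamma$ has covolume one. The same holds if $s$, $s'$ and $|a|^2/X$ are confined to other balls and intervals.

For $Y\subseteq\Gamma$, define a Radon measure on $G^v$ by
\[
\mu_Y(f)=\lim_{T\to\omega}\frac1{\log T}\sum_{\substack{y\in Y\\ s,s'\in\Omega,\ 1\le|a|\le T}}|a|^{-2}f(y^v).
\]
It is finitely additive in $Y$. By \eqref{eq:count}, $\mu_\Gamma$ is a Haar measure and $\mu_{\Gamma[\fq]y_0}=\mu_\Gamma/[\Gamma:\Gamma[\fq]]$. Let $\dens(Y)$ be the essential supremum of $d\mu_Y/d\mu_\Gamma$.

Since $\Gamma$ is not amenable, a set of positive density can have infinitely many disjoint translates. We show that this fails once the set is multiplied by a dense normal set. The statement is modelled on the amenability half of Margulis's Normal Subgroup Theorem.

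\begin{proposition}\label{prop:translate}
Let $\Gamma'=\Gamma[\fq]$, and let $E\subseteq\Gamma'$ be dense and invariant under conjugation by $\Gamma'$. Let $Y$ be a subset of a coset of $\Gamma'$ with $\dens(Y)>1/(J[\Gamma:\Gamma'])$, where $J\in\mathbb N$. Then, for all $\gamma_1,\dots,\gamma_J\in\Gamma'$, two of the sets $E^2Y\gamma_i$ intersect.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:translate}}

\begin{lemma}\label{lem:generic}
Let $\varphi$ be a continuous function on $\Gamma'\backslash G_S$, let $U\subseteq G^v$ be compact and let $\epsilon>0$. For all but $o(X)$ elements $y\in\Gamma\cap B(X,U)$, the average of $\varphi(u^-(s)h(\lambda^i))$ over $1\le i\le R$ is within $\epsilon$ of the mean of $\varphi$.
\end{lemma}

\begin{proof}
By the Mautner phenomenon and strong approximation, $h(\lambda)$ acts ergodically on the compact space $\Gamma'\backslash G_S$. The set of its generic points is invariant under right multiplication by $h(K_v^\times)$, $u^+(K_v)$ and $G^v$. Hence $u^-(s)$ is generic for almost every $s$.

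In particular, the set of $s$ near $\Omega$ for which the average is off by more than $\epsilon/2$ has measure $o(1)$. For each exceptional $y$, this set contains a ball of measure $\asymp X^{-1}$ around $s(y)$. A point $s_0$ lies in $O(1)$ of these balls, since the corresponding elements $y$ lie in the translate by $u^-(s_0)h(\lambda^R)$ of a fixed compact set.
\end{proof}

\begin{lemma}\label{lem:insert}
For every $Y\subseteq\Gamma$ and $g\in G^v$, the measure $\mu_{EY}$ dominates the left translate of $\mu_Y$ by $g$.
\end{lemma}

\begin{proof}
By continuity, we may assume that $g=e^v$ for some $e\in E$ with non-zero trace. Then $e_+\ne0$, so the upper left entry $b_0$ of $e$ at $v$ is non-zero. Fix $\epsilon>0$ and a non-negative $f\in C_c(G^v)$.

Let $W$ be a small neighborhood of $1$ in $G_S$, consisting of the elements $w=k\,u^-(x)$, where $x$ ranges over a ball and $k$ ranges over a product of balls in $h(K_v^\times)u^+(K_v)G^v$. For $w\in W$ write
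\[
(w^{-1}ew)_v=u^-(\sigma)h(b)u^+(\sigma'),
\]
so that $b$ is close to $b_0$. Put $W'=\{w\,u^-(\sigma)\mid w\in W\}$. For fixed $k$, the map $x\mapsto x+\sigma$ is the M\"obius transformation defined by $(k^{-1}ek)_v$, and its derivative is $b^{-2}$. Let $m$ be the Haar measure for which $\Gamma'$ has covolume one. If $W$ is small enough, then
\[
m(W')=(1+O(\epsilon))\,|b_0|^{-2}m(W).
\]

A \emph{mark} on $y\in Y\cap B(X,G^v)$ is a pair $(i,p)$, with $\sqrt R\le i\le R-\sqrt R$ and $p\in\Gamma'$, such that $w=p^{-1}u^-(s)h(\lambda^i)$ lies in $W$. A marked element gives the element
\[
y'=pep^{-1}y=u^-(s)h(\lambda^i)\cdot w^{-1}ew\cdot h(a\lambda^{-i})u^+(s')y^v
\]
of $EY$. Its coordinates at $v$ are $s+\lambda^{-2i}\sigma$, $ab$ and $s'+o(1)$, and its component in $G^v$ is close to $e^vy^v$. Moreover,
\begin{equation}\label{eq:mark}
p^{-1}u^-(s+\lambda^{-2i}\sigma)h(\lambda^i)=w\,u^-(\sigma)\in W',
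\end{equation}
and $y$ is determined by $y'$ and $p$.

Restrict the components in $G^v$ to a compact set. By Lemma \ref{lem:generic}, all but $o(X)$ elements $y$ have $(1+O(\epsilon))R\,m(W)$ marks. By the same lemma and \eqref{eq:mark}, all but $o(X)$ elements $y'$ come from at most $(1+O(\epsilon))R\,m(W')$ marked elements. The exceptional ones come from $O(R)$. We discard the $y$ for which $s$ or $s'$ is within $\epsilon$ of the boundary of $\Omega$; by \eqref{eq:count} there are $O(\epsilon X)$ of them.

Now sum $R^{-1}|ab|^{-2}f(y'^v)$ over all marked elements with $|a|\le T$. Grouping the terms once by $y$ and once by $y'$, and dividing by $|b_0|^{-2}m(W)\log T$, we get
\[
\int f(e^vx)\,d\mu_Y(x)\le\mu_{EY}(f)+O(\epsilon).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:translate}]
Let $\gamma\in\Gamma'$ and $y_0\in Y$. For every $\gamma'\in y_0^{-1}Ey_0\gamma$ we have $Y\gamma'\subseteq EY\gamma$. Choose $\gamma'$ very close to $1$ at $v$. Right multiplication by $\gamma'$ translates $y^v$, and it changes $s$, $s'$ and $\log|a|$ by at most $\epsilon$. By \eqref{eq:count}, $\dens(Y\gamma')\ge\dens(Y)-O(\epsilon)$. Hence $\dens(EY\gamma)\ge\dens(Y)$.

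Lemma \ref{lem:insert}, applied to $EY\gamma$, now gives $\mu_{E^2Y\gamma}\ge\dens(Y)\,\mu_\Gamma$. All the sets $E^2Y\gamma$ lie in $\Gamma'y_0$, so $J$ of them cannot be pairwise disjoint.
\end{proof}

\section{Units in the centralizer of a commutator}\label{sec:units}

The goal of this section is the following proposition.

\begin{proposition}\label{prop:units}
There are positive integers $k$, $M$, $J$ and a power $\ff$ of $\fb$ with the following property. Let $\fm$ be a product of $M$ distinct good primes that split in $L_0$ and whose norms are at least $M$ and congruent to $1$ modulo $2^k$. Put $\fq=\ff\fm^3$. Then there are a prime $\pi\mid\fm$, an element $u_0\in\Gamma$ and a subset $Y$ of a coset of $\Gamma[\fq]$ such that:
\begin{enumerate}
\item $\dens(Y)>1/(J[\Gamma:\Gamma[\fq]])$.
\item All four entries of $u_0$ are non-zero modulo $\pi$.
\item Every $y\in Y$ is diagonal modulo $\pi$, and $[\alpha,y]$ commutes with an element of $\Gamma[\pi]u_0$.
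\end{enumerate}
\end{proposition}

The proof bounds a first moment of R\'edei's conditions by the method of Nair and Tenenbaum \cite{NT}. This combination was used for $4$-ranks in thin families by Koymans, Pagano and Sofos \cite{KPS}. Here we also need to control the large prime factors, which is possible because the discriminant splits into linear factors.

\subsection{A family of quadratic fields}

For $y\in G$ put $z=[\alpha,y]$, $n=n(y)$ and
\[
\ell_1=n,\qquad\ell_2=1+n,\qquad\ell_3=4-d_0n,\qquad\ell=\ell_1\ell_2\ell_3 .
\]
By \eqref{eq:trace}, $\disc(z)=-d_0\ell_1\ell_3$. For $y\in\Gamma$, no good prime divides two of the $\ell_i$.

Fix a compact product of balls $U\subseteq G^v$ on which $\ell$ is non-zero at every place and $\disc(z)$ is a square at $v'$. This is possible because $n$ can be $-d_0$ times a small square at $v'$. Fix a power $\ff$ of $\fb$ and a coset of $\Gamma[\ff]$ on which $y_\pm$ are integral and the valuations of the $\ell_i$ at the bad primes are constant.

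\emph{In the rest of this section, implied constants do not depend on $M$ or $\fm$, and $X$ is large in terms of $\fm$.} We assume that $k\ge3$. The letter $\fp$ denotes primes that do not divide $\fb\fm$.

Let $\cA$ be the set of $y\in B(X,U)$ in the chosen coset such that, for each $\pi\mid\fm$, the element $y$ is diagonal modulo $\pi$ and $n\equiv\varpi^2$ modulo $\pi^3$. The condition at $\pi$ has density $|\pi|^{-3}(|\pi|-1)/(|\pi|+1)$. Since $|\pi|\ge M$, we get $|\cA|\asymp X'$, where $X'=X/|\fm|^3$.

Call a product of balls around $0$ in $\prod_{w\in S}K_w$ a \emph{box}. For $y\in\cA$, the element $n\in A$ lies in a fixed box of volume $O(X)$, and each ideal $\ell_iA$ has norm $\asymp X$. Let $\fn_i$ be the part of $\ell_iA$ prime to $\fb\fm$. The field $L=K(z)$ splits at $v$, at $v'$ and at every $\pi\mid\fm$.

Let $r(\fn)$ be the number of ideals of relative norm $\fn$ in the integral closure of $A$ in $L_0$. Thus $r(\fp)=1+\chi_0(\fp)$, where $\chi_0$ is the character of $L_0/K$. On $\cA$, the absolute values of $y_\pm$ at the places over $S$ are fixed up to bounded factors. Their valuations over $\fm$ are fixed, and those over $\fb$ are bounded. Hence
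\begin{equation}\label{eq:mult}
\text{each value of $n$ comes from }O\bigl(r(\fn_1)r(\fn_2)\bigr)\text{ elements of }\cA .
\end{equation}

A box of volume $x$ contains $cx/|\fe|+O(1+(x/|\fe|)^{1-1/[K:\mathbb Q]})$ elements of each residue class modulo $\fe$, where $c$ is a constant (cf.\ \cite[V, \S2]{Lan}). The upper bound sieve \cite[Chapter 6]{FI} gives the following two estimates.
\begin{enumerate}
\item[(S1)] Let $\fe$ be prime to $\fb\fm$, with $|\fe|\le X^{1-\epsilon}$. Consider the $n$ in our box and in a given class modulo $\fe\fm^3$ such that every $\fp\mid\ell$ with $|\fp|\le X^\delta$ divides $\fe$. Their number is
\[
\ll_{\delta,\epsilon}\frac{X'}{|\fe|(\log X)^3}\prod_{\fp\mid\fe}\Bigl(1+\frac6{|\fp|}\Bigr).
\]
\item[(S2)] Let $|\fe|\le x^{1/2}$. In a box of volume $O(x)$, an invertible class modulo $\fe$ contains $\ll x/(|(A/\fe)^\times|\log x)$ elements that have no good prime factor of norm at most $x^{1/4}$.
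\end{enumerate}

\subsection{Sifting}

\begin{lemma}\label{lem:sift}
There are $\delta,\eta>0$, independent of $M$ and $\fm$, such that the set $\cA'$ of $y\in\cA$ with the following properties has size $\gg X'$.
\begin{enumerate}
\item\label{it:gap} $\fn_1\fn_2\fn_3$ is square-free and has no prime factor with norm in $(X^{\eta^2},X^\delta]$.
\item\label{it:smooth} The product $\fs$ of its prime factors of norm at most $X^{\eta^2}$ satisfies $|\fs|\le X^\eta$.
\item\label{it:middle} $\fn_3$ has no divisor with norm in $[X^{1/2-2\eta},X^{1/2+\eta}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Counting the solutions of $\nr(y_+)=1+n$ and $\theta\nr(y_-)=n$ shows that the condition $\fp\mid\ell$ has density $(2r(\fp)+1)/|\fp|+O(|\fp|^{-2})$ in $\Gamma_\fp$, and that this is less than $1/2$. The condition $\fp^2\mid\ell$ has density $O(|\fp|^{-2})$.

Remove from $\cA$ the elements for which $\fp^2\mid\ell$ with $|\fp|\le X^{\eta^2}$, or $\fp\mid\ell$ with $X^{\eta^2}<|\fp|\le X^\delta$. Fix $\delta$ small in terms of $\kappa$. By \eqref{eq:count} and the fundamental lemma of the sieve, $\asymp\eta^6X'$ elements remain. For each $\fp$ of norm at most $X^{\eta^2}$, the proportion of them with $\fp\mid\ell$ is $O(1/|\fp|)$. In this proof the constants do not depend on $\eta$.

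By \eqref{eq:mult} and the divisor bound, at most $X^{1-\delta+o(1)}$ of the remaining elements have $\fp^2\mid\ell$ with $|\fp|>X^\delta$. So almost all of them satisfy \ref{it:gap}. The average of $\log|\fs|$ is $O(\eta^2\log X)$, so \ref{it:smooth} fails for a proportion $O(\eta)$.

Suppose that \ref{it:gap} and \ref{it:smooth} hold and \ref{it:middle} fails. Then $\fn_3$ has a divisor $\fc$ with norm in $[X^{1/2-3\eta},X^{1/2+\eta}]$, all of whose prime factors have norm greater than $X^\delta$. The sum of $1/|\fc|$ over such ideals is $O(\eta)$. Write $\fs=\fs_1\fs_2\fs_3$ with $\fs_i\mid\fn_i$. Only $O(1)$ prime factors of $\fn_1\fn_2$ do not divide $\fs$, so the bound in \eqref{eq:mult} is $O(r(\fs_1)r(\fs_2))$. Apply (S1) with $\fe=\fs\fc$ and $\epsilon=1/4$, and sum over $\fc$ and the $\fs_i$. The number of these $y$ is
\[
\ll\frac{\eta X'}{(\log X)^3}\prod_{|\fp|\le X^{\eta^2}}\Bigl(1+\frac{2r(\fp)+1}{|\fp|}\Bigr)\ll\eta^7X'.
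\]
Now take $\eta$ small.
\end{proof}

From here on, $\delta$ and $\eta$ are fixed.

\subsection{A sum over square classes}

For $b\in K^\times/K^{\times2}$, let $\fd(b)$ be the product of the good primes at which $b$ has odd valuation. Each ideal is $\fd(b)$ for $O(1)$ classes $b$. Define multiplicative functions on square-free ideals by
\[
w(\fp)=r(\fp)+1,\qquad w'(\fp)=\tfrac12w(\fp)(1+6/|\fp|).
\]
Their mean values on primes are $2$ and $1$. Let $\Pi_b(x)$ be the product of $1+w(\fp)/|\fp|$ over the $\fp$ with $|\fp|\le x$ such that $b$ is a square in $K_\fp$.

\begin{lemma}\label{lem:sum}
Let $b$ range over the non-trivial classes with $|\fd(b)|\le X$ that are squares in $K_\pi$ for all $\pi\mid\fm$. Then
\[
\sum_b\frac{w'(\fd(b))}{|\fd(b)|}\,\Pi_b(X)\ll2^{-M}(\log X)^2 .
\]
\end{lemma}

\begin{proof}
For a fixed $b\ne1$ we have $\Pi_b(X)\ll_b(\log X)^{3/2}$, so finitely many classes can be ignored. We may thus assume that $\fd=\fd(b)$ has the form $\fp_0\fd'$, where $\fp_0$ is a prime factor of largest norm, $Z<|\fp_0|\le Z^2$, and $Z=2^{2^i}$ is at least $|\fm|^4$.

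Let $\chi$ be a non-trivial quadratic Hecke character whose conductor has norm $O(x_0)$, where $x_0\geq2$. Then
\[
\sum_{x_0<|\fp|\le x}\chi(\fp)/|\fp|\le O(1).
\]
Indeed, the sum up to $x$ equals $\log L(1+1/\log x,\chi)+O(1)$, and the Hadamard product gives $-L'/L(\sigma,\chi)\le O(\log x_0)$ for $1<\sigma\le3$.

Let $\chi_b$ be the character of $K(\sqrt b)$. We have
\[
w\cdot\tfrac12(1+\chi_b)=1+\tfrac12\chi_0+\chi_b+\tfrac12\chi_0\chi_b .
\]
Use the inequality above for $|\fp|>|\fd|$, and drop the condition on $b$ for $Z<|\fp|\le|\fd|$. This gives
\begin{equation}\label{eq:Pi}
\Pi_b(X)\ll\Pi_b(Z)\,\frac{\log|\fd|\,\log X}{(\log Z)^2}.
\end{equation}

Next, $\Pi_b(Z)\ll\sum w(\fc)/|\fc|$, where $\fc$ ranges over the square-free ideals of norm at most $Z^{1/4}$ composed of primes $\fp$ at which $b$ is a square. To see this, fix a small $\epsilon$ and note that $\Pi_b(Z)\ll\Pi_b(Z^\epsilon)$. In the expansion of the last product, the weighted average of $\log|\fc|$ is $O(\epsilon\log Z)$, so the terms with $|\fc|\le Z^{1/4}$ make up at least half of it.

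Fix $\fd'$ and $\fc$, and a class $b'$ with $\fd(b')=\fd'$. Suppose that $x/2<|\fp_0|\le x$. Then $b/b'$ is represented by an element of a fixed box of volume $O(x)$ whose only good prime factor is $\fp_0$. Let $\nu$ be the number of prime factors of $\fc$. If $b$ is a square at all primes dividing $\fc\fm$, then this element lies in a fixed set of invertible classes modulo $\fc\fm$ of proportion $2^{-M-\nu}$. By (S2) and summation over dyadic $x$, these $b$ satisfy $\sum1/|\fp_0|\ll2^{-M-\nu}$. Summing over $\fc$, we get for fixed $\fd'$ that
\[
\sum_b\frac{\Pi_b(Z)}{|\fp_0|}\ll2^{-M}\prod_{|\fp|\le Z}\Bigl(1+\frac{w(\fp)}{2|\fp|}\Bigr)\ll2^{-M}\log Z .
\]
The prime factors of $\fd'$ have norm at most $Z^2$, so
\[
\sum_{\fd'}\frac{w'(\fd')}{|\fd'|}\log(Z^2|\fd'|)\ll(\log Z)^2 .
\]
By \eqref{eq:Pi}, a given $Z$ contributes $O(2^{-M}\log Z\log X)$. Finally, sum over $Z=2^{2^i}\le X$.
\end{proof}

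\subsection{Genus theory}

For $y\in\cA'$, let $T_y$ be the group of units of norm one in the integral closure of $A$ in $L=K(z)$. A superscript $1$ denotes the elements of norm one.

\begin{lemma}\label{lem:genus}
The number of $y\in\cA'$ such that $T_y$ consists of squares in $L_\pi^1$ for all $\pi\mid\fm$ is $O(2^{-M}X')$.
\end{lemma}

\begin{proof}
Let $\sn:L^1\to K^\times/K^{\times2}$ be the homomorphism $x/\bar x\mapsto\nr(x)$. Its kernel is the group of squares in $L^1$, and it is compatible with completion. We have
\[
\sn(-1)=-\disc(z),\qquad\sn(z)=\ell_3,\qquad\sn(-z)=d_0\ell_1 .
\]

Let $u\in T_y$ and $b=\sn(u)$. At a prime that is unramified in $L$, we can write $u=x/\bar x$ with $x$ a local unit, so $b$ has even valuation. A prime $\fp\mid\fn_1\fn_3$ is odd and ramifies in $L$, so one of $\pm u$ is a square in $L_\fp^1$. Hence $\fd=\fd(b)$ divides $\fn_1\fn_3$, and
\begin{equation}\label{eq:redei}
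b\in K_\fp^{\times2}\ \text{ for }\fp\mid\fn_1\fn_3/\fd,\qquad-b\disc(z)\in K_\fp^{\times2}\ \text{ for }\fp\mid\fd .
\end{equation}

Since $L$ splits at $v$ and $v'$, Dirichlet's theorem shows that $T_y$ has rank at least two. It also contains $-1$, so $\sn(T_y)$ has at least eight elements. Choose $b$ in it outside the subgroup generated by $\sn(z)$ and $\sn(-z)$. Write $\fd=\fd_1\fd_3$ with $\fd_i\mid\fn_i$. Multiplication by $\sn(-z)$ or $\sn(z)$ replaces $\fd_1$ or $\fd_3$ by the complementary divisor. We may therefore assume that $|\fd_i|\le|\fn_i|^{1/2}$. By Lemma \ref{lem:sift}, $|\fd|\ll X^{1-2\eta}$. If $y$ is as in the statement, then $b$ is one of the classes in Lemma \ref{lem:sum}.

Now fix $b$, $\fd_1$ and $\fd_3$, and count the possible $y$. For $i=1,2,3$, let $\fs_i'$ be the product of the primes that divide $\fn_i$ and $\fs$ but not $\fd$. By \eqref{eq:redei}, $b$ is a square at the primes dividing $\fs_1'\fs_3'$. For each $\fp$ dividing both $\fd$ and $\fs$, the same formula leaves at most $|\fp|/2$ classes for $n$ modulo $\fp^2$. Only $O(1)$ prime factors of $\fd$ do not divide $\fs$.

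The primes dividing $\fd_1$ split in $L_0$, so the bound in \eqref{eq:mult} is $O(r(\fd_1)r(\fs_1')r(\fs_2'))$. Apply (S1) with $\fe=\fd\fs$, whose norm is $O(X^{1-\eta})$. Summing over the $\fs_i'$, the count is
\[
\ll\frac{X'}{(\log X)^3}\cdot\frac{r(\fd_1)}{|\fd|}\prod_{\fp\mid\fd}\frac{1+6/|\fp|}2\cdot\Pi_b(X)\prod_{|\fp|\le X}\Bigl(1+\frac{r(\fp)}{|\fp|}\Bigr).
\]
The last product is $O(\log X)$. The sum over the factorizations $\fd=\fd_1\fd_3$ is therefore
\[
\ll\frac{X'}{(\log X)^2}\cdot\frac{w'(\fd)}{|\fd|}\,\Pi_b(X),
\]
and Lemma \ref{lem:sum} finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:units}}

Let $y\in\cA'$. The order $A[z]$ is maximal at every prime that does not divide $\fb\fm$, because $\fn_1\fn_3$ is square-free. For $\pi\mid\fm$, the off-diagonal entries of $y$ have valuation one. It follows that $z=1+\varpi\xi$, where $\xi\in\cO_\pi$ is antidiagonal and invertible modulo $\pi$. Thus $L\cap\cO$ is maximal at $\pi$ as well. At the bad primes, the valuations of $\disc(z)$ are fixed. Hence there is an integer $e_0$, independent of $y$, $M$ and $\fm$, such that $T_y^{e_0}\subseteq\Gamma$. Let $2^k$ be the largest power of $2$ that divides $8e_0$.

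By Lemmas \ref{lem:sift} and \ref{lem:genus}, we can fix $M$ so that the following holds for all large $X$: for $\gg X'$ elements $y\in\cA'$, there are $\pi\mid\fm$ and $u\in T_y$ such that $u$ is not a square in $L_\pi^1$. The reduction of $u$ is then a non-square in the cyclic group $k_\pi[\xi]^1$ of order $|\pi|-1$, so its order is divisible by $2^k$. Consequently, every element of order $8$ in $k_\pi[\xi]^1$ is the reduction of a power of $u^{e_0}$, that is, of an element of $\Gamma$ that commutes with $z$. An element of order $8$ has the form $c+c'\xi$ with $cc'\ne0$, so its four entries are non-zero.

Take the union of these sets of $y$ over all large $X$. It gives mass $\gg|\fm|^{-3}$ to $U$, and it meets $O([\Gamma:\Gamma[\fq]]/|\fm|^3)$ cosets of $\Gamma[\fq]$. Partition it according to $\pi$ and the coset. One of the parts, $Y$, has $\dens(Y)\gg1/(M[\Gamma:\Gamma[\fq]])$. The reduction of $\xi$ is constant on $Y$. Let $u_0\in\Gamma$ be a lift of an element of order $8$ in $k_\pi[\xi]^1$. \qed

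\section{Conjugation by non-integral elements}\label{sec:steps}

We now work in the ultrapower. Let $F_0$ be the field obtained from $H_{L_0}$ by adjoining the $2^k$th roots of unity. It is unramified at the good primes. Call a good prime $\pi$ \emph{admissible} if $|\pi|\ge M$ and $\pi$ splits completely in $F_0$. For such a prime there is $t_\pi\in L_0^{*\times}$ that lies in $\cU_\fp$ for $\fp\ne\pi$, and whose two diagonal entries at $\pi$ have valuations $1$ and $0$.

\begin{definition}
An element $g\in G(K^*)$ is a \emph{$\pi$-step} if $g\in\Gamma_\fp$ for all $\fp\ne\pi$ and $g\in\Gamma_\pi\diag(\varpi,\varpi^{-1})\Gamma_\pi$.
\end{definition}

By strong approximation, the $\pi$-steps form a single double coset of $\Gamma^*$.

\begin{definition}\label{def:regular}
An admissible prime $\pi$ is \emph{regular} if there are a $\pi$-step $\beta$, an ideal $\fq\subseteq\fa\pi^2$ that is a finite product of primes, and a subgroup $\Theta$ of index at most $J$ in $\Gamma^*[\fq]$, such that $[\beta,x]\in N$ for all $x\in\Theta$.
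\end{definition}

\begin{proposition}\label{prop:regular}
Fewer than $M$ admissible primes fail to be regular.
\end{proposition}

\begin{proof}
Given $M$ admissible primes, take $\pi$, $\fq$, $u_0$ and $Y$ from Proposition \ref{prop:units}. We show that $\pi$ is regular. Put $t=t_\pi$ and $g=tu_0$. Conjugation by $t$ maps the elements of $\Gamma^*$ that are diagonal modulo $\pi$ into $\Gamma^*$. In particular, $\Gamma^*[\pi]$ normalizes $N^g$.

Let $y\in Y$ and $z=[\alpha,y]$. Since $t$ commutes with $\alpha$, we have $tzt^{-1}=[\alpha,tyt^{-1}]\in N$. Choose $u'\in\Gamma^*[\pi]$ such that $u'u_0$ commutes with $z$. Then
\[
tzt^{-1}=(tu't^{-1})\,gzg^{-1}\,(tu't^{-1})^{-1},
\]
and $tu't^{-1}\in\Gamma^*$. Hence $[\alpha,y]\in N^g$.

The identity $[\alpha,xy]=\alpha x\alpha^{-1}[\alpha,y]x^{-1}$ shows that
\[
\Theta_0=\{x\in\Gamma^*[\fq]\mid[\alpha,x]\in N^g\}
\]
is a subgroup and that $Y$ lies in a single coset $\Theta_0y_0$. The group $\Theta_0$ contains $\Gamma^*[\fq]\cap N^g\cap N^{g\alpha}$, which is normal in $\Gamma^*[\fq]$ and is dense by Lemma \ref{lem:intersect}. So $\Theta_0$ contains an internal dense set $E$ that is invariant under conjugation by $\Gamma^*[\fq]$. We have $E^2Y\gamma\subseteq\Theta_0y_0\gamma$ for all $\gamma\in\Gamma^*[\fq]$. By Proposition \ref{prop:translate}, the index of $\Theta_0$ in $\Gamma^*[\fq]$ is less than $J$.

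Put $\beta=g\alpha g^{-1}$ and $\Theta=g\Theta_0g^{-1}\cap\Gamma^*[\fq\pi]$. Then $\Theta$ has index at most $J$ in $\Gamma^*[\fq\pi]$, and $[\beta,\Theta]\subseteq N$. The entries of $u_0$ are non-zero modulo $\pi$ and $\alpha$ is not scalar modulo $\pi$, so the off-diagonal entries of $u_0\alpha u_0^{-1}$ are units at $\pi$. It follows that $\beta$ is a $\pi$-step.
\end{proof}

In particular, when $F\supseteq F_0$, Lemma \ref{lem:cheb} produces regular primes. So does Lemma \ref{lem:gcd}, if $\pi$ is admissible.

\section{Conjugacy classes in $G(K)$}\label{sec:rational}

\begin{proposition}\label{prop:rational}
The normal closure $H$ of $\alpha$ in $G(K^*)$ contains $\Delta^*$.
\end{proposition}

We use the following theorem of Colliot-Th\'el\`ene, Coray and Sansuc.

\begin{theorem}[\cite{CCS}]\label{thm:CCS}
Let $q,q_1,q_2$ be non-degenerate binary quadratic forms over a number field, and assume that $q_2$ is anisotropic. If the subvariety of $\mathbb P^5$ defined by
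\[
q(u_1,v_1)=q_1(x,x'),\qquad q(u_2,v_2)=q_2(x,x')
\]
has a smooth point over every completion, then it has a rational point.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:rational}]
Give $G(K^*)$ the topology defined by internal open conditions at hyperfinite sets of places. Let $G^\circ$ consist of the elements that lie in $\Delta_\fp$ for every prime $\fp$ where $D$ ramifies. This is an open subgroup that contains $\Delta^*$ and is normal in $D^{*\times}$.

A fixed power of $\gcl_{G(K_w)}(\alpha)$ contains $\Delta_w$ if $w$ is a prime where $D$ ramifies, and equals $G(K_w)$ at every other place. By weak approximation, the closure of $H$ contains $G^\circ$. The same is true of $H^g=g^{-1}Hg$, for $g\in D^{*\times}$. Note that $H^g$ depends only on $\nr(g)$. It is enough to show that $H$ is open.

\medskip\noindent\emph{Step 1: $[\alpha,y]\in H^g$ for all $y\in G^\circ$ and $g\in D^{*\times}$.}
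Fix $g$. The $y$ with this property form a subgroup that contains $H^g\cap G^\circ$. So it suffices to find a non-empty open set of them.

Let $P$ be the hyperfinite set of places where $\nr(g)$ is not a local norm from $L_0$, and let $w\in P$. By \eqref{eq:trace}, as $y$ varies near $1$ in $G(K_w)$, the element $\disc[\alpha,y]$ meets every square class in $\theta\nr(L_{0,w}^\times)$. One of these classes is different from that of $d_0$. Indeed, if $w$ is finite there are at least two of them. If $w$ is real, then $\nr(g)<0$, so $D$ splits at $w$ and $\theta>0>d_0$.

Thus there is a non-empty open set of $y\in G^\circ$ for which $L=K^*([\alpha,y])$ is a quadratic field and $L_w\not\cong L_{0,w}$ for all $w\in P$. For these $y$, the quaternary form $\nr|_{L_0}\perp-\nr(g)\nr|_L$ is isotropic at every place: outside $P$ by the definition of $P$, and on $P$ because its discriminant is not a square. By the Hasse--Minkowski theorem, $\nr(g)=\nr(x_0x_1)$ for some $x_0\in L_0^{*\times}$ and $x_1\in L^\times$. Now $\alpha\in H^{x_0}$, so $[\alpha,y]\in H^{x_0}$. Since $[\alpha,y]$ commutes with $x_1$, it lies in $H^{x_0x_1}=H^g$.

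\medskip\noindent\emph{Step 2: $H$ is open.}
Choose $y\in\Delta$ such that $\alpha'=[\alpha,y]$ is non-central. By Step 1, $H$ contains the group $H'$ generated by the $D^{*\times}$-conjugates of $\alpha'$. By the Skolem--Noether theorem, membership in $H'$ depends only on the trace.

Put $a=\tr(\alpha')$ and $L'=K(\alpha')$, and write $D=L'\oplus L'j'$ with $j'^2=\theta'$. Define
\[
f_c(x)=x^2-acx+a^2+c^2-4 .
\]
The discriminant of $f_c$ is $(a^2-4)(c^2-4)$. The conditions $\tr(w)=x$ and $\tr(\alpha'w)=c$ on $w\in D$ determine its component $w_+\in L'$, and $(4-a^2)(\nr(w_+)-1)=f_c(x)$. Hence they are satisfied by an element of $G$ that does not commute with $\alpha'$ if and only if $f_c(x)\in\theta'\nr(L'^\times)$.

Let $\gamma\in G(K^*)$ have trace $c$, and suppose that some $x\in K^*$ satisfies
\begin{equation}\label{eq:two}
f_a(x)\in\theta'\nr(L'^{*\times}),\qquad f_c(x)\in\theta'\nr(L'^{*\times}).
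\end{equation}
The first condition shows that $H'$ contains the elements of trace $x$. The second then shows that $\gamma\in H'$. If $f_a(x)=0$, the first conclusion still holds, with $w=w_+$.

Choose a conjugate $\alpha''$ of $\alpha'$ that does not commute with it, and a conjugate $w_0$ of $\alpha'^{-1}\alpha''$ that does not commute with $\alpha'$. Then \eqref{eq:two} holds for $x=\tr(w_0)$ and $c=c_0:=\tr(\alpha'w_0)$. Consider the $\gamma$ for which $c$ is close to $c_0$ at the places where $D$ ramifies, and $(a^2-4)(c^2-4)$ is a non-square at one further prime. They form a non-empty open set.

For such a $\gamma$, apply Theorem \ref{thm:CCS} to $q=\theta'\nr|_{L'}$ and the homogenizations of $f_a$ and $f_c$. Where $D$ ramifies there is a smooth point with $(x,x')=(\tr(w_0),1)$. Where $D$ splits, $\theta'$ is a norm, so there is one with $(x,x')=(1,0)$. We obtain a rational point. It has $x'\ne0$, because $\theta'$ is not a global norm. Hence $\gamma\in H'$.
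\end{proof}

\section{Nilpotence}\label{sec:nilp}

\begin{proposition}\label{prop:nilp}
There is a finite normal subgroup $V\lhd Q$ such that $Q/V$ is nilpotent of class at most two.
\end{proposition}

We begin with a single regular prime. Put $J'=J^{[\Gamma:\Delta]}$.

\begin{lemma}\label{lem:step}
For every regular prime $\pi$ there is a subgroup $V_\pi\le Q$ of order at most $J'$ with the following property. If $g$ is a $\pi$-step, $z\in N$ and $gzg^{-1}\in\Gamma^*$, then $[\rho(gzg^{-1}),Q]\subseteq V_\pi$.
\end{lemma}

\begin{proof}
Take $\beta$, $\fq$ and $\Theta$ from Definition \ref{def:regular}. By \eqref{eq:onto}, the homomorphism $x\mapsto\rho(\beta x\beta^{-1})$ maps $\Gamma^*[\fq]$ onto $Q$. It kills $N\cap\Theta$. So the image $V_0$ of $N\cap\Gamma^*[\fq]$ is a normal subgroup of $Q$ of order at most $J$. For $z\in N$ and $x\in\Gamma^*[\fq]$ we have $[z,x]\in N\cap\Gamma^*[\fq]$. This gives the claim for $g=\beta$, with $V_0$ in place of $V_\pi$. Every $\pi$-step lies in $\Gamma^*\beta\Gamma^*$, so we can let $V_\pi$ be the product of the conjugates of $V_0$ in $\Gamma^*/N$. There are at most $[\Gamma:\Delta]$ of them.
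\end{proof}

For each $g\in G(K^*)$, use Lemma \ref{lem:intersect} to choose $\fq_g\subseteq\fa$ such that $N\cap N^g$ is $\fq_g$-dense, $g\Gamma^*[\fq_g]g^{-1}\subseteq\Delta^*$, and $g\in\Gamma_\fp$ for all $\fp\nmid\fq_g$. Put
\[
Z=\{\rho(gzg^{-1})\mid g\in G(K^*),\ z\in N\cap\Gamma^*[\fq_g]\},
\]
and let $V=[Z,Q]$. This is a normal subgroup of $Q$.

\begin{lemma}\label{lem:V}
$|V|\le J'$.
\end{lemma}

\begin{proof}
Take finitely many elements $\rho(g_iz_ig_i^{-1})$ of $Z$. By Lemma \ref{lem:step}, it is enough to show that all the $g_i$ can be replaced by $\pi$-steps, for one regular prime $\pi$.

Choose distinct good primes $\fp_i$ that divide none of the ideals $\fq_{g_l}$. We are free to multiply $z_i$ by elements of $N\cap N^{g_i}$. So we may impose on it the following open conditions:
\begin{enumerate}
\item $\disc(z_i)$ has valuation one at $\fp_i$ and is a unit at $\fp_l$ for $l\ne i$.
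\item If $g_i\notin\Gamma_\fp$, then $K_\fp(z_i)$ contains an element $\tau_{i,\fp}$ of norm one with $\tau_{i,\fp}^2\in\Gamma_\fp g_i$.
\end{enumerate}
The second condition can be met arbitrarily close to $1$. Indeed, $D$ splits at such a prime. By the Cartan decomposition, the open set $\Gamma_\fp g_i$ contains a unipotent element, and hence the square of a regular semisimple element. Take $z_i$ near a non-central element of its centralizer.

Put $L_i=K^*(z_i)$, and let $\tau_i\in\I_{L_i}$ have the components above and $1$ elsewhere. Since $\nr(\tau_i)=1$, Lemma \ref{lem:cheb} applies with $P_i=\{\fp_i\}$ and $F=F_0$. We get a regular prime $\pi$ that divides no $\disc(z_i)$, and factorizations $\tau_i=k_i\fP_ix_i$ with $k_i\in\I_{L_i}\cap\cU$ and $x_i\in L_i^\times$. Then
\[
\tau_i^2=\tau_i/\bar\tau_i=(k_i/\bar k_i)(\fP_i/\bar\fP_i)(x_i/\bar x_i).
\]
Therefore $g_i\bar x_ix_i^{-1}$ is a $\pi$-step. It conjugates $z_i$ to $g_iz_ig_i^{-1}$.
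\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nilp}]
Let $\bar Q$ be the quotient of $Q/V$ by its center, and let $\bar\rho:\Delta^*\to\bar Q$ be the projection. The image of $Z$ in $\bar Q$ is trivial. Let $\Sigma$ be the group of $g\in G(K^*)$ such that $\bar\rho(gxg^{-1})=\bar\rho(x)$ for all $x$ in some principal congruence subgroup.

Let $g\in G(K^*)$. If $g^{-1}xg\in\Gamma^*[\fq_g]$, then
\[
\rho([g\alpha g^{-1},x])=\rho(g[\alpha,g^{-1}xg]g^{-1})\in Z .
\]
Thus $g\alpha g^{-1}\in\Sigma$. By Proposition \ref{prop:rational}, $\Delta^*\subseteq\Sigma$. By \eqref{eq:onto}, $\bar Q$ is abelian.
\end{proof}

\section{The abelianization}\label{sec:ab}

Let $B=Q/[Q,Q]$, written additively, and let $\phi:\Delta^*\to B$ be the projection.

\begin{proposition}\label{prop:ab}
The group $B$ is finite.
\end{proposition}

Let $L\subseteq D^*$ be a quadratic field, let $\tau\in\I_L$, and suppose that there is an element $g\in D^{*\times}\cap\cU\tau$. For $x\in L\cap\Delta^*$ we have $gxg^{-1}\in\Delta^*$, and we put
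\[
\phi_\tau(x)=\phi(gxg^{-1}).
\]
By \eqref{eq:U}, this does not depend on $g$. It depends only on the class of $\tau$. We first compute $\phi_\tau$ when $\tau$ is a prime, and then we show that every element of $B$ has the form $\phi_\tau(y)-\phi(y)$.

\subsection{Twisting by a prime}

\begin{lemma}\label{lem:twist}
For every regular prime $\pi$ there are a subgroup $W_\pi\le B$ of order at most $J$ and homomorphisms $\psi_\pi:\Delta^*\to B/W_\pi$ and $\chi_\pi:k_\pi^\times\to B/W_\pi$ with the following property. Let $y\in\Delta^*$, assume that $\pi\nmid\disc(y)$, and let $\fP$ be a split prime of $L=K^*(y)$ over $\pi$. Then $\phi_\fP$ is defined, and for all $x\in L\cap\Delta^*$,
\[
\phi_\fP(x)\equiv\psi_\pi(x)+\chi_\pi(x\bmod\fP)\pmod{W_\pi}.
\]
\end{lemma}

\begin{proof}
Take $\beta$ and $\fq$ from Definition \ref{def:regular}. The map $x\mapsto\phi([\beta,x])$ is a homomorphism on $\Gamma^*[\fa\pi^2]$. The image $W_\pi$ of $\Gamma^*[\fq]$ has order at most $J$. For the rest of the proof, replace $B$ by $B/W_\pi$. The groups $\SL_2(A^*/\fp^i)$ are perfect for $\fp\nmid\fa$. Hence the homomorphism vanishes on $\Gamma^*[(\fa\pi)^n]$ for some $n\in\mathbb N$.

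Let $\Lambda_0=\bigcap_{i\in\mathbb N}\Gamma^*[\fa^n\pi^i]$. Let $\Lambda_1$ be the group of $g\in G(K^*)$ that lie in $\Delta_\fp$ for all $\fp\ne\pi$ and satisfy $\varpi^ig\in\cO_\pi$ for some $i\in\mathbb N$. The ring $R=A^*/\bigcap_{i\in\mathbb N}\pi^i$ is a complete discrete valuation ring with residue field $k_\pi$. Let $F$ be its fraction field. By strong approximation,
\[
\Lambda_1/\Lambda_0=\SL_2(F)\times\Phi,\qquad\Delta^*/\Lambda_0=\SL_2(R)\times\Phi,
\]
where $\Phi=\Delta/\Gamma[\fa^n]$. Since $\SL_2(R)$ is a maximal subgroup of $\SL_2(F)$, the groups $\Delta^*$ and $\beta\Delta^*\beta^{-1}$ generate $\Lambda_1$. Therefore $\phi|_{\Lambda_0}$ is invariant under $\Lambda_1$.

Conjugation by $t=t_\pi$ acts on the exact sequence
\[
\Hom(\Lambda_1,B)\to\Hom(\Lambda_0,B)^{\Lambda_1}\to H^2(\SL_2(F)\times\Phi,B).
\]
We claim that it acts trivially on the last term. As $\SL_2(F)$ is perfect, this term is $\Hom(H_2(\SL_2(F),\Z),B)\oplus H^2(\Phi,B)$. Since $\fb\subseteq4\fa$, we have $t\in K_\fp^\times\Delta_\fp$ for $\fp\mid\fa$, so $t$ acts on $\Phi$ by an inner automorphism.

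By a theorem of Suslin, $H_2(\SL_2(F),\Z)=K_2^{MW}(F)$ for every infinite field, and $\GL_2(F)$ acts trivially on this group if the third power $I^3(F)$ of the fundamental ideal of the Witt ring vanishes; see \cite[\S2]{HT}. In our case $k_\pi$ is an ultraproduct of finite fields of odd order. So every quadratic form of dimension five over $F$ is isotropic, and $I^3(F)=0$. This proves the claim.

It follows that the homomorphism $x\mapsto\phi(txt^{-1})-\phi(x)$ on $\Lambda_0$ extends to a homomorphism $\psi$ on $\Lambda_1$. Consider $\phi(txt^{-1})-\phi(x)-\psi(x)$ on $\Delta^*\cap t^{-1}\Delta^*t$. It factors through the product of $\Phi$ and an Iwahori subgroup of $\SL_2(R)$. The abelianization of the Iwahori subgroup is $k_\pi^\times$, via the upper left entry. The part coming from $\Phi$ extends to $\Delta^*$. We obtain homomorphisms $\psi_\pi$ and $\chi_\pi$ with
\[
\phi(txt^{-1})=\psi_\pi(x)+\chi_\pi(x_{11})\qquad\text{for }x\in\Delta^*\cap t^{-1}\Delta^*t .
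\]

Finally, choose $\gamma\in\Delta^*$ such that $\gamma y\gamma^{-1}$ is diagonal modulo $\pi$, with upper left entry $y\bmod\fP$. At $\pi$, the matrix $\gamma\fP\gamma^{-1}$ is congruent to $\diag(0,1)$ and its determinant has valuation one. So $\gamma\fP\gamma^{-1}\in\cU t$, that is, $t\gamma\in\cU\fP$. Apply the last formula to $\gamma x\gamma^{-1}$.
\end{proof}

\begin{lemma}\label{lem:chi}
There is $e'\in\mathbb N$ such that the image of $\chi_\pi$ has at most $e'$ elements, for every regular $\pi$.
\end{lemma}

\begin{proof}
Let $\zeta$ be an internal generator of $k_\pi^\times$. Choose $y\in\Delta^*$ that is congruent to $\diag(\zeta,\zeta^{-1})$ modulo $\pi$, and let $\fP$ be the prime of $K^*(y)$ with $y\equiv\zeta$ modulo $\fP$. Apply Lemma \ref{lem:gcd} with $F=F_0$. We get a regular prime $\pi'\nmid\disc(y)$ with a divisor $\fP'$ in the class of $\fP$, such that $\gcd(|\pi|-1,|\pi'|-1)$ divides $e$.

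Let $i\in\Z^*$ be a multiple of $|\pi'|-1$, and consider
\[
\phi_\fP(y^i)-\phi_{\bar\fP}(y^i)=\phi_{\fP'}(y^i)-\phi_{\bar\fP'}(y^i).
\]
By Lemma \ref{lem:twist}, the left side is congruent to $2\chi_\pi(\zeta^i)$ modulo $W_\pi$, and the right side lies in $W_{\pi'}$. The elements $\zeta^i$ include all $e$th powers. Hence $\chi_\pi$ kills the $e'$th powers, where $e'=2e\cdot J!$.
\end{proof}

\subsection{Elements with equal traces}

\begin{lemma}\label{lem:quadric}
Let $b\in B$, and let $P$ be a hyperfinite set of good primes. There are a non-central $y\in\Delta^*$ and an idele $\tau$ of $L=K^*(y)$ such that:
\begin{enumerate}
\item $b=\phi_\tau(y)-\phi(y)$.
\item No prime in $P$ divides $\disc(y)$, and some good prime ramifies in $L$.
\item $\tau$ acts trivially on every subfield of $H_L$ that is abelian over $K^*$ and unramified at all good primes.
\end{enumerate}
\end{lemma}

\begin{proof}
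Let $T$ consist of the bad primes and the places of $S\smallsetminus\{v\}$. For $w\in T$, choose $g_w,y_w\in\Delta_w$ such that $y_w$ is regular semisimple and $\tr[g_w,y_w]\ne2$. Choose two good primes $\fp_1,\fp_2\notin P$. Since $N$ is $\fa$-dense, there is $\gamma\in\Delta^*$ with $\phi(\gamma)=b$ such that $\gamma$ is close to $[g_w,y_w]$ for $w\in T$, the valuation of $\tr(\gamma)-2$ at $\fp_1$ is one, and $\disc(\gamma)$ is a unit at $\fp_2$.

The rest of the argument is coordinatewise, so we drop the stars. Put $m=\gamma-1$, and note that $\nr(m)=-\tr(m)\neq0$. We look for an integral point on the smooth quadric
\[
\mathcal X=\{y\in G\mid\tr(\gamma y)=\tr(y)\}.
\]
The map $y\mapsto\xi=my$ identifies $\mathcal X$ with the set of elements of trace $0$ and norm $\nr(m)$.

\medskip\noindent\emph{Local points.}
At $v$ take any point. For $w\in T$, take a point $y$ close to $y_w$. Then $\gamma y$ is close to $g_wy_wg_w^{-1}$ and has the same trace as $y$, so the two are conjugate under $\Delta_w$.

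Let $\fp$ be good, and let $m_0\ne0$ be the reduction of a primitive multiple of $m$. The equation $\tr(m_0y)=0$ defines a smooth surface in $\SL_2$ over $k_\fp$ with at least $|\fp|^2-|\fp|$ points. At most $4|\fp|$ of them have trace $\pm2$. For $\fp\ne\fp_2$, we can therefore take a point $y\in\Gamma_\fp$ for which $\disc(y)$ is a unit.

Modulo $\fp_2$, the matrix $m$ is non-scalar and has non-zero trace. So there is a nilpotent $\nu\neq0$ with $\tr(m\nu)=-\tr(m)$. The functions $\tr(my)$ and $\tr(y)$ have independent differentials at $1+\nu$. By Hensel's lemma, we can take a point $y\in\Gamma_{\fp_2}$ for which $\disc(y)$ has valuation one.

At $\fp_1$ we have some extra freedom. In a suitable basis $m$ reduces to the matrix unit $e_{12}$. Then $m\cO_{\fp_1}$ consists of the matrices whose second row vanishes modulo $\fp_1$, the reduction of $y$ is upper triangular, and $\xi$ reduces to $y_{22}e_{12}$. Choose a non-square unit $c$ with $cy_{22}\not\equiv\pm1$. Conjugating $\xi$ by $\diag(c,1)$ gives a second point of $\Gamma_{\fp_1}$ with unit discriminant.

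\medskip\noindent\emph{A global point.}
By the Hasse--Minkowski theorem there is a rational point $\xi_0$. Our adelic point is $h\xi_0h^{-1}$, for an idele $h$ of $D$. The field $L'=K(\xi_0)$ ramifies at $\fp_1$, so $c$ is not a local norm from it. By choosing between the two points at $\fp_1$, we can arrange that $\nr(h)$ lies in the index two subgroup $K^\times\nr(\mathbb A_{L'}^\times)$ of the ideles of $K$.

After multiplying $h$ by an idele of $L'$, we have $\nr(h)\in K^\times$. By the norm theorem, $\nr(h)=\nr(h_0)$ for some $h_0\in D^\times$. Thus the adelic point is conjugate under $G(\mathbb A_K)$ to the rational point $h_0\xi_0h_0^{-1}$. By strong approximation, it is a limit of rational points away from $v$.

We get $y\in\Delta\cap\mathcal X$ that has the local properties above at $T$, at $P$, at $\fp_2$ and at the good primes dividing $\tr(m)$. In particular, the second claim holds. Such points have infinitely many traces, and these can be kept bounded away from $v$. So we may also assume that $|\tr(y)|$ is large at $v$, and hence that $v$ splits in $L$.

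\medskip\noindent\emph{The idele.}
At every good prime, $y$ and $\gamma y$ are non-scalar modulo $\fp$. Indeed, if one of them were scalar, then $\fp$ would divide both $\tr(m)$ and $\disc(y)$. Hence they are conjugate under $\cU_\fp=\GL_2(A_\fp)$. They are conjugate under $\Delta_w$ for $w\in T$, and under $G(K_v)$ because $v$ splits in $L$.

So $\gamma y=kyk^{-1}$ for an idele $k$ of $D$ whose part away from $S$ lies in $\cU$, and whose norm lies in $\prod_{\fp\text{ good}}A_\fp^\times$. Choose $g\in D^\times$ with $\gamma y=gyg^{-1}$, and put $\tau=k^{-1}g$. This is an idele of $L$, and $\phi_\tau(y)=\phi(\gamma y)$. Its norm lies in $K^\times\prod_{\fp\text{ good}}A_\fp^\times$, which gives the third claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ab}}

Let $b_1,\dots,b_n\in B$. Applying Lemma \ref{lem:quadric} repeatedly, write $b_i=\phi_{\tau_i}(y_i)-\phi(y_i)$, where the sets $P_i$ of good primes dividing $\disc(y_i)$ are pairwise disjoint. Let $P$ be their union.

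The group $\Delta^*$ maps onto the internal product $\prod_{\fp\in P}\SL_2(k_\fp)$, in which every element is a product of boundedly many commutators. So there are $y_i'\in y_i[\Delta^*,\Delta^*]$ such that no prime in $P$ divides $\disc(y_i')$. Let $F$ be the compositum of $F_0$ and the fields $H_{K^*(y_i')}$. It is unramified at $P$.

Lemma \ref{lem:cheb} gives a regular prime $\pi$ that divides none of the discriminants. It has a divisor $\fP_i$ in $K^*(y_i)$ with the class of $\tau_i$, and a divisor $\fP_i'$ in $K^*(y_i')$ with trivial class. Thus $\phi(y_i)=\phi(y_i')=\phi_{\fP_i'}(y_i')$. Since $\psi_\pi(y_i)=\psi_\pi(y_i')$, Lemma \ref{lem:twist} gives
\[
b_i=\phi_{\fP_i}(y_i)-\phi_{\fP_i'}(y_i')\equiv\chi_\pi(y_i\bmod\fP_i)-\chi_\pi(y_i'\bmod\fP_i')\pmod{W_\pi}.
\]
By Lemma \ref{lem:chi}, all the $b_i$ lie in a group of order at most $Je'$. As they were arbitrary, $|B|\le Je'$. \qed

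\section{Proof of Theorem \ref{thm:main}}\label{sec:end}

A nilpotent group with finite abelianization is finite. By Propositions \ref{prop:nilp} and \ref{prop:ab}, $Q$ is finite, so $N$ has finite index in $\Gamma^*$. Thus there is a finite set $F$ such that $\Gamma^*$ is the increasing union of the internal sets $F\gcl_{\Gamma^*}(\alpha)^n$, for $n\in\mathbb N$. By countable saturation, one of these sets is $\Gamma^*$. By \L o\'s's theorem we obtain, for every $\alpha$ as in Setting \ref{set:alpha}:
\begin{equation}\label{eq:cover}
\text{finitely many translates of some $\gcl_\Gamma(\alpha)^n$ cover $\Gamma$.}
\end{equation}

Now let $C\subseteq\Lambda$ be invariant under conjugation. We may assume that $C$ is symmetric, contains $1$ and generates an infinite group. Identify a finite index subgroup of $\Lambda$ with a finite index subgroup $\Gamma_1$ of $\Gamma$. By Margulis's Normal Subgroup Theorem \cite{Mar}, $\langle C\rangle\cap\Gamma_1$ contains a finite index normal subgroup $\Gamma_2$ of $\Gamma$. This subgroup is dense in $\SL_2(K_v)$, so it contains an element $\alpha$ as in Setting \ref{set:alpha}.

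The set $\gcl_\Gamma(\alpha)$ is a finite union of $\Gamma_1$-conjugacy classes of elements of $\langle C\rangle$, so it is contained in a power of $C$. By \eqref{eq:cover}, $\Lambda=F'C^n$ for some $n$ and some finite set $F'$. Then $\langle C\rangle=(F'\cap\langle C\rangle)\,C^n$, and therefore $C$ has finite width. \qed

\end{document}
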